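\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\sm}{\setminus}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}

\begin{document}

\begin{frontmatter}
\title{On Node-Weighted Steiner Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a graph with non-negative vertex weights, in which each pair from a set of $k$ terminals demands at most $r$ edge-disjoint paths. A {\em Steiner network} is a set of vertices whose induced subgraph meets all the demands. For every $\eta>0$, we give a deterministic polynomial-time algorithm that approximates the lightest Steiner network within a factor $(1+\eta)\log k+O_\eta(r\log 2r)$. This improves on Nutov's ratio $O(r\log k)$, and the coefficient of $\log k$ cannot be less than $1$ unless $\mathrm P=\mathrm{NP}$. For Steiner trees and forests we obtain the ratio $\log k+4$, and for connected dominating sets in graphs of maximum degree $\Delta$ we obtain $\log\Delta+5$. This closes the gaps left by Guha and Khuller in 1999.
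\end{abstract}
\end{frontmatter}

\section{Introduction}

Let $G=(V,E)$ be a graph with weights $w:V\to[0,\infty)$ and a set $T$ of $k\geq2$ {\em terminals}. Each pair $u,v$ of terminals has a {\em demand} $\rho(u,v)\in\{0,1,\dots,r\}$. A {\em Steiner network} is a set $F\supseteq T$ such that $G[F]$ contains $\rho(u,v)$ edge-disjoint paths between $u$ and $v$, for every such pair. We assume that one exists, and seek one of minimum weight. The case $r=1$ is the {\em node-weighted Steiner forest problem}, and if all demands equal $1$ it is the {\em node-weighted Steiner tree problem}. Since the terminals belong to every solution, we take their weights to be zero. All logarithms are natural.

\medskip

One may think of the vertices as sites for routers, and of the demands as the protection against link failures that pairs of customers require. Weights on edges can be modeled by subdivision. When only edges have weights, Jain~\cite{J} gave a $2$-approximation. Vertex weights are harder, because a router is paid for once however many customers it serves. In particular, a set cover instance becomes a Steiner tree instance if we join each set to its elements and to a common root. By the theorem of Dinur and Steurer~\cite{DS}, the ratio $(1-\eta)\log k$ is therefore impossible for any $\eta>0$, unless $\mathrm P=\mathrm{NP}$.

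Klein and Ravi~\cite{KR} obtained the ratio $2\log k$ for trees and forests. Guha and Khuller~\cite{GK2} improved this to $(1.35+\eta)\log k$ for trees and about $1.61\log k$ for forests. For general demands, Nutov~\cite{N} obtained $O(r\log k)$, by raising the connectivity one unit at a time and losing a logarithm at each level. These are the best ratios known to us for general graphs. Better ones are available in planar graphs and minor-closed families~\cite{CEV,DHK}. Two questions remain from this work: what is the correct coefficient of $\log k$, and must the logarithm be paid at every level?

\subsection{Steiner networks}

Let $\Delta\geq2$ be an upper bound on the degrees of the vertices of positive weight, and let $D=\min\{\Delta,k\}$. Our main theorem answers both questions.

\begin{theorem}\label{main}
For every $\eta>0$ there is a constant $C_\eta$ and a deterministic polynomial-time algorithm that finds a Steiner network of weight at most
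\[ (1+\eta)\log D+C_\eta\, r\log 2r \]
times the minimum.
\end{theorem}

Thus the approximation threshold is asymptotic to $\log k$ for every fixed $r$, and the ratio is $O(\log k)$ for all $r=O(\log k/\log\log k)$. The proof is in Section~\ref{proof}.

\medskip

The method shares its two-round outline with the work of Chen, Kim, Tait and Verstraete~\cite{CKTV} on coupon colorings, where every vertex must collect all colors from its neighbors. They obtain the sharp constant by coloring in two rounds. The first round is random and stops at the coupon collector's threshold. By then each of a small set of reserved vertices has only a short list of colors missed by its neighbors, and a second round on these lists costs a lower order term.

Our collectors are sets of vertices that are not yet well enough connected, and their coupons are the vertices on their boundaries. The first round buys random vertices until the threshold $\log D$. The second round is a primal-dual algorithm that pays separately for every collector. Used alone it may lose a factor $D$, but after the first round it is cheap. Two points need new arguments. First, a collector that receives a coupon is not finished, but only merges with the others that received the same coupon. Second, one first round has to serve all $r$ levels, although the collectors at each level depend on the solution at the level below.

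We use the primal-dual method of Goemans and Williamson~\cite{GW} and of Williamson, Goemans, Mihail and Vazirani~\cite{WGMV}. Exponential decay of a potential under sampling appears in C\u{a}linescu, Chekuri and Vondr\'ak~\cite{CCV} and in Byrka, Grandoni, Rothvoss and Sanit\`a~\cite{BGRS}. Our derandomization is the relative greedy method of Zelikovsky~\cite{Z}. The overlapping of the levels was suggested by Karger's theorem~\cite{K} that one sample from a matroid contains many disjoint bases.

\subsection{Forests and dominating sets}

For connectivity one, the error term can be made a small constant. A function $f:2^T\to\{0,1\}$ is {\em proper} if $f(\emptyset)=0$, $f(S)=f(T\sm S)$, and $f(S\cup S')\leq\max\{f(S),f(S')\}$ for disjoint $S,S'$. For $S\subseteq V$ we write $f(S)$ for $f(S\cap T)$. A set $F\supseteq T$ is {\em feasible} if $f$ vanishes on every component of $G[F]$. Steiner forests arise when $f(S)=1$ means that $S$ separates a pair of demand $1$. Let $\Gamma(S)$ be the set of vertices outside $S$ with a neighbor in $S$. Every feasible set meets $\Gamma(S)$ whenever $f(S)=1$.

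A {\em connected dominating set} of a connected graph is a set that induces a connected subgraph and meets every closed neighborhood. It also meets every vertex cut. Guha and Khuller approximated the lightest such set in an $n$-vertex graph within $3\log n$ in~\cite{GK1}, and within $(1.35+\eta)\log n$ in~\cite{GK2}. In terms of the degree, a ratio of about $2\log\Delta$ is known~\cite{ZR}.

In both problems, let $W^*$ be the minimum of $\sum_v x(v)w(v)$ over all $x\geq0$ that give total value at least $1$ to each of the sets just listed. Then $W^*$ is at most the optimum. We prove the next theorem in Section~\ref{forests}.

\begin{theorem}\label{second}
Let $G$ be a connected graph.
\begin{center}
\begin{tabular}{lp{4.7in}}
{\rm 1.} & For a proper function given by an oracle, a feasible set of weight at most $(\log D+4)W^*$ can be found in polynomial time.\\
{\rm 2.} & A connected dominating set of weight at most $(\log\Delta+5)W^*$ can be found in polynomial time.\\
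{\rm 3.} & If $G$ is $\kappa$-connected and has maximum degree at most $\Delta$, then there is a random connected dominating set that contains each vertex with probability at most $(\log\Delta+5)/\kappa$.
\end{tabular}
\end{center}
\end{theorem}

Both algorithms are deterministic, and both problems are NP-hard to approximate within $\log\Delta-O(\log\log\Delta)$, by results of Trevisan~\cite{T} and of Chleb\'ik and Chleb\'ikov\'a~\cite{CC}. Theorem~\ref{second}.3 sharpens the bound $O(\log n)/\kappa$ of Censor-Hillel, Ghaffari and Kuhn~\cite{CGK} (see also~\cite{EKV}). It is asymptotically tight, since random $\Delta$-regular graphs are $\Delta$-connected~\cite{B} and have domination number $(1+o(1))n\log\Delta/\Delta$~\cite{AW}.

\section{Buying forests and dominating sets}\label{forests}

All our first rounds use the following lemma, which is proved in Section~\ref{tools}. In applications, $\Psi(R)$ bounds the cost of the second round when the first round has bought $R$. We write $R+v$ for $R\cup\{v\}$ and $x(S)$ for $\sum_{v\in S}x(v)$.

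\begin{lemma}\label{two}
Let $w,x:V\to[0,\infty)$ satisfy $\sum_v x(v)w(v)\leq W$, and let $a\geq1$ and $b\geq0$. Suppose that $\Psi:2^V\to[0,\infty)$ satisfies $\Psi(\emptyset)\leq aW$ and
\begin{equation}\label{drift}
\sum_{v\in V}x(v)\bigl(\Psi(R)-\Psi(R+v)\bigr)\geq\Psi(R)-b
\end{equation}
for all $R\subseteq V$. Then some $R\subseteq V$ has
\[ w(R)+\Psi(R)\leq b+(1+\log a)W.\]
Such a set can be found deterministically with $O(|V|^2)$ evaluations of $\Psi$, without knowing $x$.
\end{lemma}

In the first two proofs below, $x$ is an optimal fractional solution and $W=W^*$.

\bigskip

{\bf Proof of Theorem \ref{second}.1.} We first define the collectors. Let $B_0$ be the set of vertices of weight zero, and give every other vertex an account, initially empty. Suppose $B_{i-1}$ is not feasible. Let $\cC_i$ be the set of components $C$ of $G[B_{i-1}]$ with $f(C)=1$, and let $Y_i=\bigcup_{C\in\cC_i}\Gamma(C)$. Pay the same amount $\epsilon_i\geq0$ into the account of each vertex of $Y_i$, where $\epsilon_i$ is least such that the account of some $v_i\in Y_i$ reaches $w(v_i)$. Put $B_i=B_{i-1}+v_i$. The process ends with a feasible set $B_m$. For every $v$,
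\begin{equation}\label{account}
\sum_{i:\,v\in Y_i}\epsilon_i\leq w(v),
\end{equation}
with equality for $v_1,\dots,v_m$. In particular $\sum_i\epsilon_i\,x(Y_i)\leq W$.

Given $R$, link $C,C'\in\cC_i$ if $\Gamma(C)\cap\Gamma(C')$ meets $R$. Let $q_i(R)$ be the number of classes of the equivalence relation generated by these links, and put
\[ \Psi(R)=2\sum_i\epsilon_i\,q_i(R).\]
For $v\in Y_i$, let $d(v)$ be the number of classes containing some $C$ with $v\in\Gamma(C)$. Adding $v$ to $R$ lowers $q_i$ by $d(v)-1$, and adding a vertex outside $Y_i$ has no effect on $q_i$. Since $x(\Gamma(C))\geq1$ for all $C\in\cC_i$, we have $\sum_{v\in Y_i}x(v)d(v)\geq q_i(R)$. Therefore
\[ \sum_v x(v)\bigl(q_i(R)-q_i(R+v)\bigr)\geq q_i(R)-x(Y_i),\]
which gives (\ref{drift}) with $b=2W$. Also $d(v)\leq D$, so $q_i(\emptyset)\leq Dx(Y_i)$ and $\Psi(\emptyset)\leq2DW$. By Lemma~\ref{two}, we find $R$ with
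\[ w(R)+\Psi(R)\leq(3+\log2D)W\leq(\log D+4)W.\]

For the second round, start with $B_m\cup R$ and examine $v_m,\dots,v_1$ in this order. Delete a vertex if it is not in $R$ and the remaining set is feasible. Let $F$ be the result. We show that $w(F\sm R)\leq\Psi(R)$. By the equality in (\ref{account}), it suffices to prove that $Q_i=(Y_i\cap F)\sm R$ has size at most $2q_i(R)$. Counts of this kind are used in~\cite{CEV,DHK}.

Fix $i$ and let $F'=F\cup B_{i-1}$. Supersets of feasible sets are feasible, so $F'$ is feasible. If $v\in Q_i$, then $F'\sm\{v\}$ is not feasible, because the current set contained $F'$ when $v$ was examined. Thus $f$ vanishes on the component of $G[F']$ containing $v$, but not on all the pieces into which the removal of $v$ breaks it. As $f$ is proper, it equals $1$ on at least two of these pieces. Each of the two contains a member of $\cC_i$.

In $G[F']$, contract each component of $G[B_{i-1}\cup R]$ that contains a member of $\cC_i$ to a red vertex. There are at most $q_i(R)$ red vertices, and every $v\in Q_i$ separates two red vertices of its component. For each $v\in Q_i$, choose an edge $e_v$ from $v$ to a red vertex. These edges form a forest, which we extend to a maximal forest of the contracted graph. In this forest, both sides of each $e_v$ contain a red vertex. Hence all the edges $e_v$ survive when we repeatedly delete non-red vertices of degree at most one. In the remaining forest the non-red vertices have degree at least two, so the red degrees sum to at most $2q_i(R)$. Therefore $|Q_i|\leq2q_i(R)$. \qed

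\bigskip

{\bf Proof of Theorem \ref{second}.2.} Let $\mu(v)$ be the least weight in the closed neighborhood $N[v]$, and let $\alpha(R)$ be the sum of $\mu(v)$ over all $v$ with $N[v]\cap R=\emptyset$. Since $x(N[v])\geq1$, the function $\alpha$ satisfies (\ref{drift}) with $b=0$. Moreover,
\[ \alpha(\emptyset)\leq\sum_v\sum_{u\in N[v]}x(u)w(u)\leq(\Delta+1)W.\]

For $t>0$, let $X_t=\{v:w(v)\geq t\}$ and $G_t(R)=G-(X_t\sm R)$. If $G_t(R)$ has $q$ components, put $c_t(R)=\max\{q-1,0\}$. Define $\beta(R)=\int_0^\infty c_t(R)\,dt$. For $v\in X_t\sm R$, let $d(v)$ be the number of components of $G_t(R)$ adjacent to $v$. Adding $v$ to $R$ lowers $q$ by $d(v)-1$. If $q\geq2$, then $\Gamma(C)\subseteq X_t\sm R$ is a vertex cut for every component $C$, so $\sum_{v\in X_t\sm R}x(v)d(v)\geq q$. It follows that
\[ \sum_v x(v)\bigl(c_t(R)-c_t(R+v)\bigr)\geq c_t(R)-x(X_t)\quad\mbox{and}\quad c_t(R)\leq\Delta x(X_t).\]
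Both inequalities also hold if $q\leq1$, since adding a vertex raises $c_t$ by at most one. Now $\int_0^\infty x(X_t)\,dt=W$. So $\beta$ satisfies (\ref{drift}) with $b=W$, and $\beta(\emptyset)\leq\Delta W$. Applying Lemma~\ref{two} to $\Psi=3\alpha+2\beta$, with $a=7\Delta$ and $b=2W$, we find $R$ with
\[ w(R)+\Psi(R)\leq(3+\log7\Delta)W\leq(\log\Delta+5)W.\]

In the second round, add to $R$ a lightest vertex of $N[v]$ for each undominated $v$. This gives a dominating set $R'$ with $w(R'\sm R)\leq\alpha(R)$. An added vertex $u$ affects $c_t$ only for $t\leq w(u)$, so $\beta(R')\leq\beta(R)+\alpha(R)$.

Form an auxiliary multigraph on $R'$, with an edge for each path of $G$ that joins two vertices of $R'$ and has at most two interior vertices. The length of this edge is the largest weight of an interior vertex outside $R'$, or zero if there is none. Assign to each vertex a member of $R'$ that dominates it, assigning members of $R'$ to themselves. Adjacent vertices of $G_t(R')$ are assigned members that are equal or are joined by an auxiliary edge of length less than $t$. So the auxiliary edges of length less than $t$ form at most $c_t(R')+1$ components. A minimum spanning tree therefore has at most $c_t(R')$ edges of length at least $t$, and its total length is at most $\beta(R')$. Adding the corresponding paths makes $R'$ connected, at a cost of at most $2\beta(R')$. Altogether the second round costs at most $3\alpha(R)+2\beta(R)=\Psi(R)$. \qed

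\bigskip

{\bf Proof of Theorem \ref{second}.3.} The constant function $1/\kappa$ is a fractional solution. By Theorem~\ref{second}.2, for every $w$ there is a connected dominating set of weight at most $(\log\Delta+5)w(V)/\kappa$. The minimax theorem gives the required distribution. \qed

\section{Probabilistic tools}\label{tools}

It remains to analyze the first round. We do so by sampling, and then remove the randomness.

\bigskip

{\bf Proof of Lemma \ref{two}.} If $W=0$, then $R=\emptyset$ works, so assume $W>0$. Let $R_t$ contain each vertex $v$ independently with probability $1-e^{-tx(v)}$. Then $\mathbb E\,w(R_t)\leq tW$. The expectation of $\Psi(R_t)$ is multilinear in these probabilities, and differentiating gives
\[ \frac{d}{dt}\,\mathbb E\,\Psi(R_t)=-\,\mathbb E\sum_v x(v)\bigl(\Psi(R_t)-\Psi(R_t+v)\bigr)\leq b-\mathbb E\,\Psi(R_t).\]
Hence $\mathbb E\,\Psi(R_t)\leq b+aWe^{-t}$. Stopping at $t=\log a$ proves that $R$ exists.

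For the algorithm, start with $R=\emptyset$ and write $g(v)=\Psi(R)-\Psi(R+v)$. As long as some vertex has $g(v)>w(v)$, add such a vertex with $g(v)/w(v)$ as large as possible, giving priority to vertices of weight zero. Define
\[ h(y)=\begin{cases}y&\mbox{if }y\leq b+W,\\ b+W+W\log\bigl((y-b)/W\bigr)&\mbox{if }y>b+W.\end{cases}\]
This function is increasing and concave. We claim that $w(R)+h(\Psi(R))$ never increases. This is clear when the chosen vertex $v$ has weight zero. Otherwise $\lambda=g(v)/w(v)>1$, and $g(u)\leq\lambda w(u)$ for all $u$. By (\ref{drift}), $\Psi(R)-b\leq\lambda W$, so $h'(\Psi(R))\geq1/\lambda$. By concavity, $h(\Psi(R))$ falls by at least $g(v)/\lambda=w(v)$, as claimed.

At the end $g(u)\leq w(u)$ for all $u$, so (\ref{drift}) gives $\Psi(R)\leq b+W$. Consequently
\[ w(R)+\Psi(R)=w(R)+h(\Psi(R))\leq h(\Psi(\emptyset))\leq b+(1+\log a)W. \]
This proves the lemma. \qed

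\section{Proof of Theorem \ref{main}}\label{proof}

Let $x$ be the indicator function of an optimal network, and let $W$ be its weight. If $W=0$, we output the vertices of weight zero. Otherwise, let $w_0$ be least such that the vertices of weight at most $w_0$ form a Steiner network. Then $w_0\leq W\leq|V|w_0$. By trying $O(\log|V|)$ values and keeping the best output, we may assume that we know a number $W'\in[W,2W]$.

When the algorithm buys a vertex, its weight is reset to zero. Below, $w$ denotes the current weights, so that $\sum_v x(v)w(v)\leq W$ throughout. Vertices of weight zero count as bought.

Subdivide every edge of $G$ once, and work in the subdivided graph from now on. Each edge has exactly one end in $V$, which we call its {\em owner}. Let $E(R)$ be the set of edges with owners in $R$. The {\em cost} of an edge is the weight of its owner, and $c(H)$ is the total cost of an edge set $H$. We say that $H$ is {\em $j$-good} if it contains $\min\{\rho(u,v),j\}$ edge-disjoint paths between each pair $u,v$ of terminals. A set $F$ with $T\subseteq F\subseteq V$ is a Steiner network if and only if $E(F)$ is $r$-good. So it suffices to buy the owners of an $r$-good set.

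\bigskip

{\bf Deficient sets.} An edge {\em leaves} a set $S$ if exactly one of its ends is in $S$. An edge set {\em covers} a family if every member is left by one of its edges. We say that $S$ {\em splits} $M$ if both $M\cap S$ and $M\sm S$ are nonempty.

For a $(j-1)$-good set $H$, let $\cF_j(H)$ be the family of vertex sets that separate a pair of demand at least $j$ and are left by exactly $j-1$ edges of $H$. By Menger's theorem, $\cF_j(H\cup K)$ consists of the members of $\cF_j(H)$ that are left by no edge of $K\sm H$, and $H\cup K$ is $j$-good if and only if this family is empty.

It is shown in~\cite{WGMV} that $\cF_j(H)$ is {\em uncrossable}: if $S$ and $S'$ are members, then so are both $S\cap S'$ and $S\cup S'$, or both $S\sm S'$ and $S'\sm S$. The minimal members are called {\em cores}, and can be found by maximum flow computations. No member splits a core, since uncrossing would produce a smaller member. In particular the cores are disjoint. Each contains a terminal, so there are at most $k$ of them. We need a slight extension of the degree count in~\cite{WGMV}.

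\begin{lemma}\label{ends}
Let $K$ be an inclusion-minimal cover of an uncrossable family $\cF$. Let $M_1,\dots,M_q$ be nonempty sets such that every member of $\cF$ contains at least one of them and splits none. Then at most $2q$ ends of edges of $K$ lie in $M_1\cup\dots\cup M_q$.
\end{lemma}

\begin{proof}
By minimality, each $e\in K$ has a witness $S_e\in\cF$ that is left by $e$ and by no other edge of $K$. Choose the witnesses to minimize $\sum|S_e|$, and then to maximize $\sum|S_e|^2$. Suppose $S_e$ and $S_{e'}$ intersect and neither contains the other. Uncrossing gives two new members of $\cF$, and no edge leaves more of the new sets than of the old ones. Both new sets are covered by $K$, so they are witnesses for $e$ and $e'$ in some order. This contradicts our choice.

The witnesses and the whole vertex set therefore form a rooted tree under inclusion. Place each vertex at the smallest node that contains it. The two ends of $e\in K$ are placed at $S_e$ and at its parent, so the number of ends at a node equals its degree. Each $M_i$ is placed at a single node, which we mark. Every leaf other than the root is marked. Thus all unmarked nodes except possibly the root have degree at least two, and the marked degrees sum to at most $2q$.
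\end{proof}

{\bf The collectors.} Fix $j$ and a $(j-1)$-good set $H$. We define a process in continuous time, called the {\em growth from $H$ at level $j$}. Each edge outside $H$ has a load, initially zero, and is {\em tight} once its load equals its cost. Let $A(s)$ be the set of tight edges at time $s$, and let $\cC(s)$ be the set of cores of $\cF_j(H\cup A(s))$. The load of an edge increases at a rate equal to the number of cores it leaves. A tight edge leaves no core, so loads never exceed costs. The process ends when there are no cores, and the set of cores changes only when a new edge becomes tight. Put
\[ \Lambda=\int_0^\infty|\cC(s)|\,ds.\]

The families $\cF_j(H\cup A(s))$ decrease with time. So a core splits no earlier core, and contains a core from each earlier time. Tracing back through the finitely many changes, we see that every core at time $s'$ is the last term of an increasing chain $C_s\in\cC(s)$, $0\leq s\leq s'$.

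For a core $C$, let $O(C)$ be the set of owners of edges outside $H$ that leave $C$. Every $j$-good set $J$ has an edge outside $H$ leaving $C$. It follows that
\begin{equation}\label{dual}
x(O(C))\geq1\qquad\mbox{and}\qquad\Lambda\leq c(J)\ \mbox{ for every $j$-good }J,
\end{equation}
where the second inequality comes from summing the loads on $J\sm H$.

\begin{lemma}\label{sweep}
Let $C\in\cC(s_0)$ and $v\in O(C)$. Suppose $C$ is contained in a core $C_s\in\cC(s)$ for every $s\in[s_0,s_0+2w(v)]$. Then $v\notin O(C')$ for all cores $C'$ at times $s\geq s_0+2w(v)$.
\end{lemma}

\begin{proof}
The sets $C_s$ increase with $s$. Let $e\notin H$ be an edge owned by $v$ that leaves $C$, and let $s_1=s_0+w(v)$. If $v\notin C_{s_1}$, then $e$ leaves $C_s$ throughout $[s_0,s_1]$. It is then tight at time $s_1$ and still leaves a core, which is impossible. So $v\in C_{s_1}$. Now every edge outside $H$ owned by $v$ either lies inside $C_s$ for some $s\leq s_1+w(v)$, or is tight by time $s_1+w(v)$. In both cases it leaves no core from then on.
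\end{proof}

We record that
\begin{equation}\label{start}
\Lambda\leq2DW.
\end{equation}
Indeed, taking $J$ in (\ref{dual}) to be the edges owned by the optimal network gives $\Lambda\leq\Delta W$. Also, take an increasing chain of cores $C_s$ that runs through the whole process. By Lemma~\ref{sweep}, each $v$ lies in $O(C_s)$ for total time at most $2w(v)$. Since $x(O(C_s))\geq1$, the process lasts for time at most $2W$, and so $\Lambda\leq2kW$.

\bigskip

{\bf First round of buying.} Given $R\subseteq V$, link $C,C'\in\cC(s)$ if $O(C)\cap O(C')$ meets $R$. Let $q_s(R)$ be the number of classes of the equivalence relation generated by the links, and put
\[ \Phi(R)=\int_0^\infty q_s(R)\,ds.\]
Then $\Phi(\emptyset)=\Lambda$.

\begin{lemma}\label{first}
For $0<\delta\leq1$, the function $\Phi$ satisfies (\ref{drift}) with $b=\delta\Lambda+4W/\delta$.
\end{lemma}

\begin{proof}
Call $C\in\cC(s)$ {\em lasting} if it is contained in a core at every time in $[s,(1+\delta)s]$. Tracing back from the disjoint cores at time $(1+\delta)s$ gives $|\cC((1+\delta)s)|$ distinct lasting cores. So the number $z(s)$ of cores at time $s$ that are not lasting satisfies
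\[ \int_0^\infty z(s)\,ds\leq\Lambda-\frac{\Lambda}{1+\delta}\leq\delta\Lambda.\]
Let $Y_s$ be the union of the sets $O(C)$ over lasting $C\in\cC(s)$. If $v\in Y_{s_0}$ and $s_0\geq2w(v)/\delta$, then Lemma~\ref{sweep} shows that $v\notin Y_s$ for $s\geq s_0+2w(v)$. Hence $v$ lies in $Y_s$ for total time at most $2w(v)/\delta+2w(v)$, and
\[ \int_0^\infty x(Y_s)\,ds\leq4W/\delta.\]

For $v\in Y_s$, let $d(v)$ be the number of classes containing a core $C$ with $v\in O(C)$. Adding $v$ to $R$ lowers $q_s$ by $d(v)-1$, and no vertex raises $q_s$. At least $q_s(R)-z(s)$ classes contain a lasting core. By (\ref{dual}), we get $\sum_{v\in Y_s}x(v)d(v)\geq q_s(R)-z(s)$, and therefore
\[ \sum_v x(v)\bigl(q_s(R)-q_s(R+v)\bigr)\geq q_s(R)-z(s)-x(Y_s).\]
Integrating over $s$ proves the lemma.
\end{proof}

{\bf Second round of buying.} We next show that $\Phi(R)$ controls the cost of completing level $j$.

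\begin{lemma}\label{repair}
For every $R\subseteq V$, we can find in polynomial time a set $K$ such that $H\cup K\cup E(R)$ is $j$-good and $c(K)\leq2\Phi(R)$.
\end{lemma}

\begin{proof}
Start with the set $K$ of all edges outside $E(R)$ that become tight. Examine them in the reverse of the order in which they became tight, breaking ties arbitrarily. Delete an edge if $H\cup K\cup E(R)$ remains $j$-good without it.

Fix $s$ and let $\cF=\cF_j(H\cup A(s)\cup E(R))$. The final set $K\sm A(s)$ is a minimal cover of $\cF$, because all of $A(s)\cup E(R)$ was present when its edges were examined. Every $S\in\cF$ contains a core from $\cC(s)$ and splits none. Suppose $C$ and $C'$ are linked by $v\in R$. Then $v$ owns edges outside $H$ that meet $C$ and $C'$. These edges have the common end $v$ and do not leave $S$, so $C$ and $C'$ are on the same side of $S$.

We may therefore apply Lemma~\ref{ends}, taking the sets $M_i$ to be the unions of the cores in each class. Edges of $A(s)$ leave no core. So at time $s$ the total load on $K$ increases at a rate of at most $2q_s(R)$. Every edge of $K$ becomes tight, and integrating gives $c(K)\leq2\Phi(R)$.
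\end{proof}

One first round can serve several growth processes at the same time.

\begin{lemma}\label{step}
Consider $m$ growth processes, run with the current weights, where the $i$th is from $H_i$ at level $j_i$ and has total growth $\Lambda_i$. Let $N\geq2$ be an integer with $\theta:=2m(\log N+4)/N\leq1/8$. Then we can find in polynomial time a set $R$ with $w(R)\leq(\log N+4)W$, and sets $K_i$ such that $H_i\cup K_i\cup E(R)$ is $j_i$-good and
\[ c(K_i)\leq\theta\Lambda_i+N^2W\qquad(1\leq i\leq m).\]
\end{lemma}

\begin{proof}
Let $\Phi_i$ be the function $\Phi$ of the $i$th process, and put
\[ b_i=\frac{\Lambda_i}{N}+4NW',\qquad\Psi=\frac{W'}{m}\sum_{i=1}^m\frac{\Phi_i}{b_i}.\]
By Lemma~\ref{first} with $\delta=1/N$, the function $\Psi$ satisfies (\ref{drift}) with $b=W'\leq2W$. Also $\Psi(\emptyset)\leq NW'\leq2NW$. Lemma~\ref{two} gives $R$ with $w(R)+\Psi(R)\leq(\log N+4)W$. As $W\leq W'$, this implies $\Phi_i(R)\leq m(\log N+4)b_i$ for each $i$. By Lemma~\ref{repair},
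\[ c(K_i)\leq2m(\log N+4)b_i\leq\theta\Lambda_i+8\theta N^2W\leq\theta\Lambda_i+N^2W.\qedhere\]
\end{proof}

{\bf Overlapping the levels.} We maintain a $j$-good set $H_j$ for each $j\leq r$, with $H_0=\emptyset$. These sets are provisional, and we do not buy their owners. Initially we construct them in turn by Lemma~\ref{repair} with $R=\emptyset$. By (\ref{start}), each then has cost at most $MW$, where $M=4rD$.

Let $N=(2r)^C$ and $\theta=2r(\log N+4)/N$. Choose the integer $C$, depending only on $\eta$, so large that for all $r\geq1$,
\begin{equation}\label{param}
\theta\leq\frac1{8r}\qquad\mbox{and}\qquad\log N+4\leq(1+\eta)\log\frac1{2\theta}.
\end{equation}
A {\em step} of the algorithm runs the growth from $H_{j-1}$ at level $j$ for every $j=1,\dots,r$, and applies Lemma~\ref{step} to these $r$ processes. It buys $R$, and simultaneously replaces each $H_j$ by $H_{j-1}\cup K_j\cup E(R)$.

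Let $a_j(t)W$ be the cost of $H_j$ after $t$ steps. By (\ref{dual}), the total growth at level $j$ is at most the cost of the old set $H_j$. The edges of $E(R)$ cost nothing once $R$ is bought. Therefore $a_0(t)=0$ and
\[ a_j(t+1)\leq a_{j-1}(t)+\theta a_j(t)+N^2.\]
We claim that
\begin{equation}\label{decay}
a_j(t)\leq M\theta^{-j}(2\theta)^t+2jN^2.
\end{equation}
This holds for $t=0$ and for $j=0$. Substituting it into the recurrence gives
\[ a_j(t+1)\leq M\theta^{-j}(2\theta)^{t+1}+(2j-1+2j\theta)N^2,\]
and $2j\theta\leq1$ by (\ref{param}). So (\ref{decay}) follows by induction.

We perform $t=\lceil\log(M\theta^{-r})/\log(1/2\theta)\rceil$ steps. By (\ref{param}) and $1/\theta\leq N$, the weight bought, divided by $W$, is at most
\begin{align*}
t(\log N+4)&\leq(1+\eta)(\log M+r\log N)+\log N+4\\
&=(1+\eta)\log D+O_\eta(r\log2r).
\end{align*}
By (\ref{decay}), we now have an $r$-good set $J$ with $c(J)\leq LW$, where $L=1+2rN^2$. Note that $\log L=O_\eta(\log2r)$ does not depend on $D$.

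\bigskip

{\bf Completing the network.} Finally we buy the levels one at a time. Suppose we have a $(j-1)$-good set $H$ of cost zero, starting with $H=\emptyset$ for $j=1$. Run the growth from $H$ at level $j$, apply Lemma~\ref{step} with $m=1$ and $N=200$, and buy $R$. Do this $\lceil\log L\rceil$ times with the same $H$, using the current weights each time.

Each repetition buys weight at most $10W$, and produces a $j$-good set of cost at most $\Lambda/8+200^2W$. By (\ref{dual}), the first value of $\Lambda$ is at most $c(J)\leq LW$, and each later value is at most the cost of the preceding $j$-good set. So the last $j$-good set has cost $O(W)$. We buy its owners, and use it as $H$ for the next level.

The $r$ levels together cost $O(r\log L)W=O_\eta(r\log2r)W$. At the end, all owners of an $r$-good set have been bought, so the bought vertices form a Steiner network of the required weight. \qed

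\section{Concluding Remarks}

$\bullet$ Theorem~\ref{main} determines the leading term for fixed $r$, but not the dependence on $r$. Nutov~\cite{N} showed that for unbounded demands a polylogarithmic ratio would give one for the densest subgraph problem with a prescribed number of vertices, so some substantial dependence on $r$ is to be expected. Can the term $r\log2r$ be replaced by $O(r)$? One may also ask whether the theorem holds when the paths must be disjoint in their non-terminal vertices as well as their edges.

\bigskip

$\bullet$ Theorem~\ref{second}.3 is a fractional statement. We do not know whether every $d$-regular $d$-connected graph has $(1-o(1))d/\log d$ disjoint connected dominating sets. This would be a connected version of the theorem of~\cite{CKTV}. Dragani\'c and Krivelevich~\cite{DK} proved it for pseudorandom graphs.

\begin{thebibliography}{99}

\bibitem{AW} N. Alon and N. Wormald, High degree graphs contain large-star factors, in: Fete of Combinatorics and Computer Science, Springer, 2010, 9--21.

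\bibitem{B} B. Bollob\'as, Random Graphs, 2nd ed., Cambridge University Press, 2001.

\bibitem{BGRS} J. Byrka, F. Grandoni, T. Rothvoss and L. Sanit\`a, Steiner tree approximation via iterative randomized rounding, J. ACM 60 (2013), Article 6.

\bibitem{CCV} G. C\u{a}linescu, C. Chekuri and J. Vondr\'ak, Disjoint bases in a polymatroid, Random Structures Algorithms 35 (2009), 418--430.

\bibitem{CGK} K. Censor-Hillel, M. Ghaffari and F. Kuhn, A new perspective on vertex connectivity, Proc. SODA 2014; arXiv:1304.4553.

\bibitem{CEV} C. Chekuri, A. Ene and A. Vakilian, Node-weighted network design in planar and minor-closed families of graphs, ACM Trans. Algorithms 17 (2021).

\bibitem{CKTV} B. Chen, J. H. Kim, M. Tait and J. Verstraete, On coupon colorings of graphs, Discrete Appl. Math. 193 (2015), 94--101.

\bibitem{CC} M. Chleb\'ik and J. Chleb\'ikov\'a, Approximation hardness of dominating set problems in bounded degree graphs, Inform. and Comput. 206 (2008), 1264--1275.

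\bibitem{DHK} E. D. Demaine, M. Hajiaghayi and P. N. Klein, Node-weighted Steiner tree and group Steiner tree in planar graphs, ACM Trans. Algorithms 10 (2014).

\bibitem{DS} I. Dinur and D. Steurer, Analytical approach to parallel repetition, Proc. STOC 2014, 624--633.

\bibitem{DK} N. Dragani\'c and M. Krivelevich, Disjoint connected dominating sets in pseudorandom graphs, arXiv:2410.16072.

\bibitem{EKV} A. Ene, N. Korula and A. Vakilian, Connected domatic packings in node-capacitated graphs, arXiv:1305.4308.

\bibitem{GW} M. X. Goemans and D. P. Williamson, A general approximation technique for constrained forest problems, SIAM J. Comput. 24 (1995), 296--317.

\bibitem{GK1} S. Guha and S. Khuller, Approximation algorithms for connected dominating sets, Algorithmica 20 (1998), 374--387.

\bibitem{GK2} S. Guha and S. Khuller, Improved methods for approximating node weighted Steiner trees and connected dominating sets, Inform. and Comput. 150 (1999), 57--74.

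\bibitem{J} K. Jain, A factor 2 approximation algorithm for the generalized Steiner network problem, Combinatorica 21 (2001), 39--60.

\bibitem{K} D. R. Karger, Random sampling and greedy sparsification for matroid optimization problems, Math. Programming 82 (1998), 41--81.

\bibitem{KR} P. Klein and R. Ravi, A nearly best-possible approximation algorithm for node-weighted Steiner trees, J. Algorithms 19 (1995), 104--115.

\bibitem{N} Z. Nutov, Approximating Steiner networks with node-weights, SIAM J. Comput. 39 (2010), 3001--3022.

\bibitem{T} L. Trevisan, Non-approximability results for optimization problems on bounded degree instances, Proc. STOC 2001, 453--461.

\bibitem{WGMV} D. P. Williamson, M. X. Goemans, M. Mihail and V. V. Vazirani, A primal-dual approximation algorithm for generalized Steiner network problems, Combinatorica 15 (1995), 435--454.

\bibitem{Z} A. Zelikovsky, Better approximation bounds for the network and Euclidean Steiner tree problems, Technical Report CS-96-06, University of Virginia, 1996.

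\bibitem{ZR} J. Zhou, Y. Ran, P. M. Pardalos, Z. Zhang, S. Tang and D.-Z. Du, A new approximation algorithm for minimum-weight $(1,m)$-connected dominating set, preprint, 2023.

\end{thebibliography}

\end{document}
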